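\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lemma}{\sc Lemma}
\newtheorem{Theorem}{\sc Theorem}
\newtheorem{Proposition}{\sc Proposition}
\newtheorem{Corollary}{\sc Corollary}
\newtheorem*{Claim}{\sc Claim}
\theoremstyle{remark}
\newtheorem{Remark}{\sc Remark}

\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\SSS}{\mathcal S}
\newcommand{\bg}{\mathbf g}
\newcommand{\bh}{\mathbf h}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}
\title{Growth of Lie algebras with an identity\\ and free subgroups of pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated Lie algebra satisfying a nontrivial identity has subexponential growth, over any field. We give an explicit bound, which places every such algebra on Petrogradsky's scale of intermediate growth. The main tool is an encoding of Lyndon--Shirshov words in an infinite graded alphabet. The method also shows that every finitely generated pro-$p$ group whose graded algebra grows exponentially contains a nonabelian free pro-$p$ subgroup. For Golod--Shafarevich groups this is a theorem of Zelmanov.
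\end{abstract}

\section{Introduction}\label{sINT}

By Shirshov's height theorem, a finitely generated associative algebra with a polynomial identity has polynomial growth. For Lie algebras this is false. In this paper we determine what restriction an identity does impose on the growth of a Lie algebra, and we draw consequences for pro-$p$ groups.

Let $B$ be a Lie or associative algebra with a fixed finite generating set. Its \textit{growth function} $g_B(n)$ is the dimension of the span of the products of at most $n$ generators. The growth is \textit{subexponential} if $\limsup\sqrt[n]{g_B(n)}\le1$. We write $\ln^{(q)}$ and $\exp^{(q)}$ for the $q$-fold iterates of the logarithm and the exponential.

\medskip

The growth is known for several families of Lie algebras with an identity. Kirillov and Kontsevich \cite{KK} showed that two generic vector fields on the line generate an algebra of intermediate growth, and Molev treated vector fields in several variables (see \cite[Section 2.3]{P3}). Lichtman \cite{Li} proved that finitely generated solvable Lie algebras have subexponential growth. To measure such growth, Petrogradsky \cite{P1} introduced a scale whose level $q\ge4$ consists of the functions
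\begin{equation}\label{eScale}
\exp\left(\frac{n}{(\ln^{(q-3)}n)^{1/\alpha}}\right),\qquad\alpha>0.
\end{equation}
He proved that the free solvable Lie algebra of derived length $q\ge4$ and rank $k\ge2$ has growth (\ref{eScale}) with $\alpha=k+o(1)$. For recent work on the growth of Lie algebras see \cite{Ba,Gf}.

For an \textit{arbitrary} identity, the known results concern the dimension $c_n$ of the multilinear part of degree $n$ in the relatively free algebra. Grishkov \cite{Gr} and Razmyslov \cite{Ra} proved that $\sqrt[n]{c_n/n!}\to0$, and Petrogradsky \cite{P2} bounded this quantity by $(1+o(1))/\ln^{(d-3)}n$ for an identity of degree $d\ge4$. For an algebra with $k$ generators, however, these estimates are weaker than the trivial bound $k^n$. This leaves the question of whether a finitely generated Lie algebra with a nontrivial identity can grow exponentially. As far as we know, it has remained open. Our first theorem answers it.

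\begin{Theorem}\label{t1}
Let $L$ be a Lie algebra over an arbitrary field, generated by $k$ elements and satisfying a nontrivial identity of degree at most $d$, where $d\ge4$. Then $L$ and its universal enveloping algebra $U(L)$ have subexponential growth. More precisely, there is a constant $C=C(k,d)$ such that, for all large $n$,
\begin{displaymath}
g_L(n)\le\exp\left(\frac{Cn}{(\ln^{(d-3)}n)^{1/(d-3)}}\right).
\end{displaymath}
\end{Theorem}

Thus the scale (\ref{eScale}) is sufficient for all finitely generated Lie algebras with an identity. Solvability of length $q$ is an identity of degree $2^q$, so the number of logarithms in such a bound has to tend to infinity with $d$.

We deduce Theorem \ref{t1} from a result on identities of representations.

\begin{Theorem}\label{t2}
Let an associative algebra $B$ be generated by $k$ elements, and let $L\subset B$ be the Lie algebra generated by the same elements. Suppose that a nonzero multilinear associative polynomial of degree $m\ge3$ vanishes on $L$. Then there is a constant $C=C(k,m)$ such that, for all large $n$,
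\begin{equation}\label{eT2}
g_B(n)\le\exp\left(\frac{Cn}{(\ln^{(m-2)}n)^{1/(m-2)}}\right).
\end{equation}
\end{Theorem}

The next statement involves neither growth nor finite generation.

\begin{Corollary}\label{c1}
If a Lie algebra $L$ satisfies a nontrivial identity, then $U(L)$ is an Ore domain.
\end{Corollary}

\begin{proof}
Any two nonzero elements $a,b$ of the domain $U(L)$ lie in $U=U(L_0)$, for some finitely generated subalgebra $L_0$. If $aU\cap bU=0$ or $Ua\cap Ub=0$, then $g_U(n+c)\ge2g_U(n)$ for a constant $c$ and all $n$. This contradicts Theorem \ref{t1}.
\end{proof}

Since Lie algebras that are locally of subexponential growth are amenable in the sense of Bartholdi \cite{Ba}, it also follows that every Lie algebra with a nontrivial identity is amenable.

\medskip

Now let $G$ be a finitely generated pro-$p$ group and $\Delta$ the augmentation ideal of its completed group algebra $\Lambda=\Fp[[G]]$. The subgroups $D_n=G\cap(1+\Delta^n)$ form the \textit{Zassenhaus filtration} of $G$. We set
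\begin{displaymath}
\beta(G)=\lim_{n\to\infty}\sqrt[n]{\dim\Delta^n/\Delta^{n+1}};
\end{displaymath}
the limit exists by submultiplicativity. The best known groups with $\beta(G)>1$ are the Golod--Shafarevich groups. Zelmanov \cite{Z1} proved that they contain nonabelian free pro-$p$ subgroups, and Ershov \cite[Section 7]{Er} extended the proof to generalized Golod--Shafarevich groups. That proof needs a presentation with few relations, and it rests on Zelmanov's nilpotency theorem for Lie algebras with an identity \cite{Z2}. We show that exponential growth alone is enough, and we do not use the nilpotency theorem.

\begin{Theorem}\label{t3}
Let $G$ be a finitely generated pro-$p$ group with $\beta=\beta(G)>1$, and let $r\ge1$.
\begin{enumerate}
\item[\emph{(i)}] If $w\ne1$ is an element of the free pro-$p$ group of rank $r$, then the solutions of $w=1$ form a set of Haar measure zero in $G^r$.
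\item[\emph{(ii)}] If $\beta^N>r$, then almost every $r$-tuple of elements of $D_N$ is a basis of a free pro-$p$ subgroup.
\end{enumerate}
In particular, a finitely generated pro-$p$ group either contains a nonabelian free pro-$p$ subgroup, or the dimensions of its factors $D_n/D_{n+1}$ grow subexponentially.
\end{Theorem}

Part (ii) can fail when $r>\beta^N$. For a free pro-$p$ group of rank $k$ we have $\beta=k$, and $k+1$ random elements generate the whole group with positive probability.

\begin{Corollary}\label{c2}
Let $\Gamma$ be a finitely generated abstract group satisfying a nontrivial law, $K$ a field, and $\varpi$ the augmentation ideal of $K\Gamma$. Then $\dim K\Gamma/\varpi^n$ grows subexponentially.
\end{Corollary}

\begin{proof}
The law holds in the pro-$p$ completion $G$ of $\Gamma$, and it is nontrivial as a pro-$p$ word. So $\beta(G)\le1$ by Theorem \ref{t3}(i). In characteristic $p$ we have $\dim K\Gamma/\varpi^n=\dim\Lambda/\Delta^n$. In characteristic $0$ the dimension is no greater, because the corresponding quotient of $\Z\Gamma$ is a finitely generated abelian group.
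\end{proof}

\medskip

We end this section with a description of the method and its sources. The starting point is the paper \cite{BO} of Bahturin and Olshanskii on the cogrowth of subideals in free Lie algebras. They count words with a forbidden subword, and they make an induction possible by passing to \textit{infinite graded alphabets}, keeping all degrees unchanged and the generating series of the alphabet convergent. Their new letters come from Lazard elimination: these are the commutators $[y,z,\ldots,z]$, and for $\deg z=1$ the series of the surviving letters $y$ is divided by $1-t$. We run an induction of this kind with the same change of the series. The difference is that the powers of $z$ are replaced by the prefixes of the word being encoded (Lemma \ref{lCode}).

The words that we forbid are descending products of Lyndon--Shirshov words. They were used by Razmyslov \cite{Ra} and Petrogradsky \cite{P2} for words without repeated letters, where the induction consists in removing the greatest letter; see \cite[Section 4]{P4}. Lemma \ref{lCode} replaces this step when letters may repeat. The pieces into which we cut a word are familiar from Duval's factorization algorithm \cite{Du} and from Parry's $\beta$-expansions \cite{Pa}.

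Theorem \ref{t3} uses a second idea of \cite{BO}, that a subalgebra with few generators is exponentially small. In our setting, $r$ elements of $D_N$ have so few possible relations that many small perturbations of a tuple satisfy almost the same relation as the tuple itself. This allows us to linearize a relation that varies with the tuple, as Wilson and Zelmanov \cite{WZ} did for a fixed relation on a coset. The outcome is an identity valid only on subspaces of small codimension. In Section \ref{sMost} we show that even this restricts the growth.

\section{Preliminaries}\label{sP}

In this section we fix the notation and recall standard facts on words, free algebras and pro-$p$ groups.

\subsection{Graded alphabets and Lyndon--Shirshov words}

A \textit{graded alphabet} is a linearly ordered set $X$ whose letters have positive integer degrees, with finitely many letters of each degree. The order need not be related to the degree. Let $W(X)$ be the monoid of words in $X$. The degree of a word is the sum of the degrees of its letters, and $|w|$ is the length of $w$. Subwords always consist of consecutive letters. For $S\subset W(X)$ and $0<t<1$ we put
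\begin{displaymath}
\HH(S)=\HH(S,t)=\sum_{w\in S}t^{\deg w}\in[0,\infty].
\end{displaymath}

We write $u\succ v$ if $u=wxu'$ and $v=wyv'$ with letters $x>y$. This makes sense also for words infinite to the right, and it is preserved when anything is appended to $u$ or to $v$. We write $u>v$ if $u\succ v$ or $u$ is a proper prefix of $v$. This is a linear order on $W(X)$. A nonempty word $w$ is a \textit{Lyndon--Shirshov word}, or \textit{LS-word}, if $w\succ v$ for each nonempty proper suffix $v$ of $w$. For instance, a word whose first letter is greater than all its other letters is an LS-word.

Let $A(X)$ be the free associative algebra over a field $K$, and $L(X)\subset A(X)$ the free Lie algebra. The following facts can be found, for the opposite order, in \cite[Chapter 5]{Lo}.

\begin{Lemma}\label{lLS}
\begin{enumerate}
\item[\emph{(a)}] Every word is uniquely a product $v_1\cdots v_s$ of LS-words with $v_1\le\dots\le v_s$, $s\ge0$.
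\item[\emph{(b)}] A word of length greater than $1$ is an LS-word if and only if it has the form $uv$ with LS-words $u>v$. In this case $uv\succ vu$.
\item[\emph{(c)}] The algebra $L(X)$ has a linear basis of elements $[w]$ indexed by the LS-words, where $[w]-w$ is a linear combination of smaller words obtained by permuting the letters of $w$.
\end{enumerate}
\end{Lemma}

An \textit{$m$-chain} is a product $u_1\cdots u_m$ of LS-words with $u_1>\dots>u_m$. We denote by $Q_m(X)$ the set of words having no $m$-chain as a subword, and by $R_m(X)$ the set of LS-words in $Q_m(X)$. Thus $Q_1(X)$ contains only the empty word, and $R_2(X)=X$ by Lemma \ref{lLS}(b).

\subsection{Normal words}

In this subsection $X$ is finite and all letters have degree $1$. The \textit{leading word} of a nonzero element of $A(X)$ is the greatest among the longest words occurring in it. The leading word of a product is the product of the leading words.

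Given an ideal $I$ of $A(X)$, a word is \textit{normal} if it is not the leading word of an element of $I$. Subwords of normal words are normal. The normal words of length at most $n$ give a basis of the image in $A(X)/I$ of the polynomials of degree at most $n$.

We call a multilinear associative polynomial $f(y_1,\ldots,y_m)$ \textit{monic} if the monomial $y_1\cdots y_m$ has coefficient $1$ in $f$.

\begin{Lemma}\label{lChain}
Let $f$ be monic, and let $c_1,\ldots,c_m\in A(X)$ have as their leading words the LS-words $u_1>\dots>u_m$. If $f(c_1,\ldots,c_m)\in I$, then the word $u_1\cdots u_m$ is not normal.
\end{Lemma}

\begin{proof}
Any other arrangement of the factors $u_i$ has two adjacent factors in increasing order. By Lemma \ref{lLS}(b), interchanging them increases the word. So $u_1\cdots u_m$ is greater than all other arrangements, and it is the leading word of $f(c_1,\ldots,c_m)$.
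\end{proof}

\begin{Lemma}\label{lCodim}
Let $V$ be a subspace of codimension $a$ in the homogeneous component $L(X)_n$. Then all but $a$ of the LS-words of length $n$ are leading words of elements of $V$.
\end{Lemma}

\begin{proof}
The nonzero elements of $V$ have exactly $\dim V$ different leading words. By Lemma \ref{lLS}(c), these are LS-words, and there are $\dim L(X)_n$ LS-words of length $n$.
\end{proof}

\subsection{The graded algebra of a pro-$p$ group}\label{ssG}

For the facts in this subsection see \cite{DDMS,Er}. Let $G$ be a finitely generated pro-$p$ group. The ideals $\Delta^n$ form a base of open neighborhoods of $0$ in $\Lambda$, and the subgroups $D_n$ are open and normal. The algebra $\gr\Lambda=\bigoplus\Delta^n/\Delta^{n+1}$ is generated by the classes of the elements $g-1$, where $g$ runs over a finite generating set of $G$. So $\gr\Lambda=A(X)/I$, where $K=\Fp$, the set $X$ is finite, and the ideal $I$ is homogeneous.

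The map $\theta_n\colon D_n\to\Delta^n/\Delta^{n+1}$, $g\mapsto g-1+\Delta^{n+1}$, is a homomorphism with kernel $D_{n+1}$. These maps take group commutators to Lie brackets. Hence $\theta_n(D_n)$ contains the image of $L(X)_n$ in $\gr\Lambda$.

For a noncommutative power series $\lambda\in\Fp\langle\langle Y_1,\ldots,Y_r\rangle\rangle$ and a tuple $\bg=(g_1,\ldots,g_r)\in G^r$, we denote by $\lambda(\bg)\in\Lambda$ the result of the substitution $Y_i\mapsto g_i-1$. It depends continuously on the pair $(\lambda,\bg)$. By the Magnus--Lazard theorem, sending the free generators to $1+Y_1,\ldots,1+Y_r$ embeds the free pro-$p$ group of rank $r$ in the units of the power series ring. Thus each $w\ne1$ gives a nonzero series $\lambda$ without constant term such that $w(\bg)-1=\lambda(\bg)$ for all $\bg$.

\section{Words without long chains}\label{sW}

Let $X$ be a graded alphabet. We call a finite or right infinite word $\omega$ \textit{dominant} if it has no subword $s$ with $s\succ\omega$. Every LS-word is dominant. A \textit{block} of $\omega$ is a word $uy$, where $y$ is a letter and $ux$ is a prefix of $\omega$ for some letter $x>y$. Here $u$ may be empty. Equivalently, the blocks are the words $q$ such that $\omega\succ q$ while no proper prefix of $q$ has this property.

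We regard the set $\mathcal B(\omega)$ of blocks, with the order $>$, as a new alphabet. Let $\vp\colon W(\mathcal B(\omega))\to W(X)$ be the homomorphism that reads each block as a word in $X$.

\begin{Lemma}\label{lBlock}
Let $\omega$ be dominant.
\begin{enumerate}
\item[\emph{(a)}] Let $uy$ and $u'y'$ be blocks. If $|u|>|u'|$, or if $u=u'$ and $y>y'$, then $uy\succ u'y'$.
\item[\emph{(b)}] Every block is an LS-word.
\item[\emph{(c)}] The map $\vp$ preserves the order $>$ and takes LS-words to LS-words.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) If $|u|>|u'|$, then $u$ begins with $u'x'$, where $x'>y'$. The second case is clear.

(b) Let $ux$ be a prefix of $\omega$ and $x>y$. A nonempty proper suffix of $uy$ has the form $sy$, where $s$ is a proper suffix of $u$. Let $s'$ be the prefix of $u$ of length $|s|+1$. Since $sx$ is a subword of the dominant word $\omega$, either $s'=sx$ or $s'\succ sx$. In both cases $s'\succ sy$, and so $uy\succ sy$.

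(c) By (a), any two different blocks are comparable under $\succ$. So $\vp$ preserves $\succ$. It also takes proper prefixes to proper prefixes, and hence preserves $>$. The last assertion follows from (b) and Lemma \ref{lLS}(b) by induction on the length.
\end{proof}

The alphabet $\mathcal B(\omega)$ depends on $\omega$, but all these alphabets embed in a single one. Let
\begin{displaymath}
X'=\{(i,y)\mid i=0,1,2,\ldots,\ y\in X\},\qquad\deg(i,y)=i+\deg y,
\end{displaymath}
where $(i,y)>(i',y')$ if $i>i'$, or if $i=i'$ and $y>y'$. This is a graded alphabet, and
\begin{equation}\label{eX}
\HH(X',t)=\frac{\HH(X,t)}{1-t}.
\end{equation}
By Lemma \ref{lBlock}(a), the map $uy\mapsto(\deg u,y)$ is an embedding of $\mathcal B(\omega)$ in $X'$ that preserves the order and the degree. The next lemma is the main step in the proof of Theorems \ref{t1} and \ref{t2}.

\begin{Lemma}\label{lCode}
For $m\ge2$ there is an injective map $R_m(X)\to X\times Q_{m-1}(X')$, $v\mapsto(z,v')$, such that $\deg v=\deg z+\deg v'$.
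\end{Lemma}

\begin{proof}
Let $v\in R_m(X)$, and let $z$ be its first letter. Every nonempty proper suffix $s$ of $v$ satisfies $v\succ s$, and so it begins with a unique block of $v$. Splitting off these blocks one after another, we get
\begin{displaymath}
v=zq_1q_2\cdots q_l,\qquad q_j\in\mathcal B(v),\quad l\ge0.
\end{displaymath}
Let $v'\in W(X')$ be the image of $q_1\cdots q_l$ under the embedding $\mathcal B(v)\to X'$. The degrees add up as required. Put $v_j=zq_1\cdots q_j$ for $0\le j\le l$.

First we recover $v$ from $(z,v')$. We know $v_0=z$. Suppose that $v_j$ is known, and let $q_{j+1}=uy$. Both $u$ and $v_ju$ are prefixes of $v$, so $u$ is a prefix of $v_ju$. It follows that $u$ is a prefix of the periodic word $v_jv_jv_j\cdots$. Such a prefix is determined by its degree. Therefore the letter $(\deg u,y)$ of $v'$ determines $v_{j+1}$, and the map is injective.

It remains to check that $v'\in Q_{m-1}(X')$. Note that
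\begin{equation}\label{ePref}
v_j>w\quad\mbox{for every word $w$ that begins with a block of $v$.}
\end{equation}
Indeed, $v\succ w$ and $v_j$ is a prefix of $v$, so either $v_j\succ w$ or $v_j$ is a proper prefix of $w$. In particular, $v_j>q_{j+1}$. By Lemmas \ref{lBlock}(b) and \ref{lLS}(b) and induction on $j$, all the $v_j$ are LS-words.

Suppose that $v'$ contains an $(m-1)$-chain. Then the word $q_1\cdots q_l$ in the alphabet $\mathcal B(v)$ contains an $(m-1)$-chain $U_1\cdots U_{m-1}$, starting, say, with the letter $q_{j+1}$. By Lemma \ref{lBlock}(c) and (\ref{ePref}),
\begin{displaymath}
v_j>\vp(U_1)>\dots>\vp(U_{m-1})
\end{displaymath}
are LS-words. Their product is a prefix of $v$, which contradicts $v\in R_m(X)$.
\end{proof}

For example, if $x>y$ are letters of degree $1$, then the LS-word $xxyxyxxyy$ splits as $x\cdot xy\cdot xy\cdot xxyy$, and $v'=(1,y)(1,y)(3,y)$.

\begin{Lemma}\label{lTower}
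Let $X$ consist of $k$ letters of degree $1$, and let $m\ge3$. Then for $0<t<1$
\begin{displaymath}
\HH(Q_m(X),t)\le\exp^{(m-1)}\left(\frac{mk}{(1-t)^{m-2}}\right).
\end{displaymath}
\end{Lemma}

\begin{proof}
Let $Y$ be any graded alphabet. By Lemma \ref{lLS}(a), a word of $Q_j(Y)$ is determined by a multiset of words from $R_j(Y)$. Hence
\begin{equation}\label{eSym}
\ln\HH(Q_j(Y))\le\sum_{v\in R_j(Y)}-\ln(1-t^{\deg v}).
\end{equation}
For $e\ge1$ we have $-\ln(1-t^e)\le t^e/(1-t^e)\le t^e/(1-t)$. So (\ref{eSym}), Lemma \ref{lCode} and (\ref{eX}) give
\begin{equation}\label{eRec}
\ln\HH(Q_{j+1}(Y))\le\frac{\HH(R_{j+1}(Y))}{1-t}\le\HH(Y')\,\HH(Q_j(Y')).
\end{equation}

Put $X_m=X$ and $X_j=X_{j+1}'$ for $j=m-1,\ldots,2$. Write $\delta=1-t$ and $a=k\delta^{-(m-2)}$. By (\ref{eX}), $\HH(X_j,t)=kt\delta^{-(m-j)}\le a$. We prove by induction that
\begin{equation}\label{eInd}
\HH(Q_j(X_j))\le\exp^{(j-1)}(ja),\qquad j=2,\ldots,m.
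\end{equation}

Let $j=2$. For $l\ge1$ we have $1-t^l\ge\delta$ and $1-t^l\ge lt^l\delta$. Since $m\ge3$, it follows that $\HH(X_2,t^l)=kt^l(1-t^l)^{-(m-2)}\le a/l$. As $R_2(X_2)=X_2$, expanding the logarithms in (\ref{eSym}) yields
\begin{displaymath}
\ln\HH(Q_2(X_2))\le\sum_{l\ge1}\frac{\HH(X_2,t^l)}{l}\le a\sum_{l\ge1}\frac1{l^2}\le2a.
\end{displaymath}

For the induction step, note that $\exp^{(q)}(b+a)\ge e^a\exp^{(q)}(b)$ for $q\ge1$ and $b\ge0$. So (\ref{eRec}) and (\ref{eInd}) give
\begin{displaymath}
\ln\HH(Q_{j+1}(X_{j+1}))\le a\exp^{(j-1)}(ja)\le\exp^{(j-1)}((j+1)a).
\end{displaymath}
This proves (\ref{eInd}). The case $j=m$ is the lemma.
\end{proof}

\section{Growth of Lie algebras with an identity}\label{sPI}

We begin with the proof of Theorem \ref{t2}.

\begin{proof}
Write $B=A(X)/I$ with $\#X=k$, adjoining a unit if necessary, so that $L$ is the image of $L(X)$. After renumbering the variables and scaling, we may assume that the given polynomial $f$ is monic. For any LS-words $u_1>\dots>u_m$ we have $f([u_1],\ldots,[u_m])\in I$. By Lemma \ref{lChain}, no $m$-chain is normal. So all normal words lie in $Q_m(X)$, and
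\begin{displaymath}
g_B(n)\le t^{-n}\,\HH(Q_m(X),t)\qquad\mbox{for }0<t<1.
\end{displaymath}
For large $n$ take $t=1-\delta$, where $\delta=(2mk/\ln^{(m-2)}n)^{1/(m-2)}\le1/2$. Then $-\ln t\le2\delta$, and by Lemma \ref{lTower}
\begin{displaymath}
\ln g_B(n)\le2n\delta+\exp^{(m-2)}\left(\tfrac12\ln^{(m-2)}n\right)\le2n\delta+\sqrt n\le3n\delta.
\end{displaymath}
In the second inequality we have used repeatedly that $\exp(\frac12\ln b)=\sqrt b\le\frac12b$ for $b\ge4$. This gives (\ref{eT2}).
\end{proof}

Now we can prove Theorem \ref{t1}.

\begin{proof}
Over any field, linearization turns a nontrivial Lie identity into a nontrivial multilinear one of no greater degree \cite{B}. Taking brackets with new variables, we obtain a nontrivial multilinear identity of degree exactly $d$. Viewed as an associative polynomial, it is nonzero and vanishes on $L\subset U(L)$. So Theorem \ref{t2} applies to $U(L)$ with $m=d$.

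By the Jacobi identity, the same Lie polynomial can be written as
\begin{displaymath}
f(\ad y_1,\ldots,\ad y_{d-1})(y_d),
\end{displaymath}
where $f$ is a nonzero multilinear associative polynomial of degree $d-1\ge3$. Let $B$ be the unital algebra of operators on $L$ generated by the adjoint operators of the $k$ generators. Then $f$ vanishes on the Lie algebra $\ad L\subset B$, and Theorem \ref{t2} applies to $B$ with $m=d-1$. Every commutator of length at most $n$ in the generators is a linear combination of elements $\ad x_1\cdots\ad x_{j-1}(x_j)$, where $j\le n$ and the $x_i$ are generators. Hence $g_L(n)\le k\,g_B(n)$, and the bound follows after increasing $C$.
\end{proof}

\begin{Remark}
For $d\ge16$, the highest level of the scale (\ref{eScale}) that is needed for identities of degree $d$ lies between $\lfloor\log_2d\rfloor$ and $d$. The lower bound comes from solvable algebras and the upper bound from Theorem \ref{t1}. We do not know the exact value.
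\end{Remark}

\section{Identities on subspaces of small codimension}\label{sMost}

In this section $X$ is finite, all letters have degree $1$, and a real number $\sigma>1$ is fixed. A set of words is \textit{thin} if it contains $O(\sigma^n)$ words of length $n$. We will show that a set of words growing faster than $\sigma^n$ and closed under taking subwords contains chains whose factors avoid prescribed thin sets.

We use three standard facts of ergodic theory; see \cite{Wa} and \cite{Sh}. Let $\Sigma\subset X^{\Z}$ be nonempty, closed and shift invariant, and let $\Sigma_l$ be the set of words of length $l$ occurring in its elements. For $\xi\in\Sigma$ we write $\xi[i,j)=\xi_i\cdots\xi_{j-1}$. Given an invariant probability measure $\mu$, let $\mu(w)$ be the probability that $\xi[0,|w|)=w$.
\begin{enumerate}
\item[(E1)] The number $\lim\frac1l\ln\#\Sigma_l$ is the supremum of the entropies of the ergodic invariant probability measures on $\Sigma$ (the variational principle).
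\item[(E2)] If $\xi_0$ is almost surely a measurable function of $(\xi_i)_{i<0}$, then $\mu$ has entropy zero.
\item[(E3)] If $\mu$ is ergodic of entropy $\eta$, then $-\frac1n\ln\mu(\xi[i-n,i))\to\eta$ almost surely, for each $i$ (the Shannon--McMillan--Breiman theorem, applied to the inverse shift).
\end{enumerate}

\begin{Lemma}\label{lErg}
Let $\NN\subset W(X)$ be closed under taking subwords, let $\NN_n$ be the set of its words of length $n$, and assume that $\beta=\lim\sqrt[n]{\#\NN_n}>\sigma$. Suppose that a thin set $T(w_1,\ldots,w_j)$ is given for every finite sequence of words, including the empty sequence. Then for each $m\ge1$ the set $\NN$ contains an $m$-chain $u_1\cdots u_m$ such that
\begin{displaymath}
u_l\notin T(u_{l+1},\ldots,u_m),\qquad l=1,\ldots,m.
\end{displaymath}
\end{Lemma}

\begin{proof}
Let $\Sigma$ consist of the two-sided infinite words whose finite subwords all lie in $\NN$. Fix $l$. By compactness, there is $c$ such that $w\in\Sigma_l$ whenever $|w|=l$ and $awb\in\NN$ for some words $a,b$ of length $c$. Hence $\#\NN_n\le(\#X)^{2c+l}(\#\Sigma_l)^{n/l}$ for large $n$, and so $\#\Sigma_l\ge\beta^l$. By (E1), there is an ergodic measure $\mu$ on $\Sigma$ of entropy $\eta>\ln\sigma>0$. From now on $\xi$ ranges over the support of $\mu$, which is compact and shift invariant.

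Let $\omega=\omega_1\omega_2\cdots$ be the lexicographically greatest of the words $\xi_1\xi_2\cdots$. Then no subword $s$ of any $\xi$ satisfies $s\succ\omega$. In particular, $\omega$ is dominant. Also, every prefix of $\omega$ has positive measure.

\smallskip
\textit{Step 1: almost every $\xi$ is a product of blocks of $\omega$.} For $i\in\Z$, let $J_i$ be the set of all $l\ge0$ such that $\xi[i-l,i)$ is a prefix of $\omega$. Call $i$ a \textit{cut} if $J_i=\{0\}$. The letter $b_i=\min\{\omega_{l+1}\mid l\in J_i\}$ depends only on $(\xi_j)_{j<i}$. By the choice of $\omega$ we have $\xi_i\le b_i$, and $i+1$ is a cut exactly when $\xi_i<b_i$. Since $\eta>0$, (E2) shows that this has positive probability. By ergodicity, the cuts of almost every $\xi$ are unbounded in both directions.

Let $i$ be a cut of such a word $\xi$. Since there is a later cut, $\xi_i\xi_{i+1}\cdots\ne\omega$. So this word begins with a block $q=\xi[i,i')$ of $\omega$. The proper prefixes of $q$ are prefixes of $\omega$, so there is no cut strictly between $i$ and $i'$. We claim that $i'$ is a cut. Suppose that $0<l\in J_{i'}$. If $l>|q|$, then $l-|q|\in J_i$, although $i$ is a cut. The case $l=|q|$ is impossible, as $q$ is not a prefix of $\omega$. If $l<|q|$, then the suffix of $q$ of length $l$ is also a prefix of $q$, although $q$ is an LS-word. Thus the cuts divide $\xi$ into blocks.

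An occurrence of a prefix of $\omega$ has no cut inside it, and so it lies within one block. By ergodicity, almost surely each prefix of $\omega$ occurs arbitrarily far to the left. So, almost surely, the lengths of the blocks to the left of any given cut are unbounded.

\smallskip
\textit{Step 2: almost every $\xi$ avoids the thin sets.} Choose $\eta'$ with $\ln\sigma<\eta'<\eta$. Fix $i\in\Z$ and a thin set $T$. The probability that the word $w=\xi[i-n,i)$ belongs to $T$ and satisfies $\mu(w)\le e^{-\eta'n}$ is $O(\sigma^ne^{-\eta'n})$, which is summable over $n$. By the Borel--Cantelli lemma and (E3), almost surely
\begin{equation}\label{eAvoid}
\xi[i-n,i)\notin T\quad\mbox{for all large }n.
\end{equation}
Only countably many thin sets are given. So almost surely (\ref{eAvoid}) holds for all of them and all $i$.

\smallskip
\textit{Step 3: the chain.} Fix $\xi$ with the properties obtained in Steps 1 and 2, and fix a cut $i_{m+1}$. Call a cut $i<i_{m+1}$ a \textit{record} if the first block of $\xi[i,i_{m+1})$ is greater than all its other blocks. By Lemma \ref{lBlock}(a), a longer block is greater than a shorter one, so there are infinitely many records. For $l=m,m-1,\ldots,1$ in turn, use (\ref{eAvoid}) to choose a record $i_l<i_{l+1}$ such that
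\begin{displaymath}
u_l=\xi[i_l,i_{l+1})\notin T(u_{l+1},\ldots,u_m).
\end{displaymath}
The first block of $u_l$ is greater than its other blocks and, for $l<m$, greater than the first block of $u_{l+1}$. So the $u_l$ form a descending sequence of LS-words in the alphabet $\mathcal B(\omega)$. By Lemma \ref{lBlock}(c), the same is true in the alphabet $X$. Finally, $u_1\cdots u_m$ is a subword of $\xi$, and so it lies in $\NN$.
\end{proof}

Let us say that a statement about a homogeneous element $c\in L(X)$ holds \textit{for most $c$} if, for all large $n$, it holds on a subspace of $L(X)_n$ of codimension $O(\sigma^n)$. When this quantifier is iterated, the subspaces, the implied constants and the meaning of ``large'' may depend on the variables quantified earlier.

\begin{Proposition}\label{pMost}
Let $I$ be a homogeneous ideal of $A(X)$, and $f(y_1,\ldots,y_m)$ a monic multilinear polynomial. Suppose that
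\begin{displaymath}
\mbox{for most }c_m,\ \mbox{for most }c_{m-1},\ \ldots,\ \mbox{for most }c_1,\quad f(c_1,\ldots,c_m)\in I.
\end{displaymath}
Then $\lim\sqrt[n]{\dim(A(X)/I)_n}\le\sigma$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lCodim}, every LS-word $u_m$ outside some thin set is the leading word of an element $c_m$ for which the statement with the remaining $m-1$ quantifiers holds. We attach this thin set to the empty sequence, and we fix one such $c_m$ for each $u_m$ outside it. In the same way, every LS-word $u_{m-1}$ outside a thin set $T(u_m)$ is the leading word of an element $c_{m-1}$ such that the statement with $m-2$ quantifiers holds for $c_{m-1},c_m$. Continuing, we define thin sets $T(u_{l+1},\ldots,u_m)$. To all other sequences we attach the empty set.

If the conclusion fails, then Lemma \ref{lErg} applies to the set of normal words. It gives a normal $m$-chain $u_1\cdots u_m$ whose factors are the leading words of elements $c_1,\ldots,c_m$ with $f(c_1,\ldots,c_m)\in I$. This contradicts Lemma \ref{lChain}.
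\end{proof}

\section{Free subgroups of pro-$p$ groups}\label{sFree}

This section contains the proof of Theorem \ref{t3}. We keep the notation of Subsection \ref{ssG} and fix $r,N\ge1$. Here $D_n^r$ is the direct product of $r$ copies of $D_n$. For a function $\Phi\colon D_N^r\to\Lambda$ and $\bh\in D_N^r$ put
\begin{displaymath}
(\partial_{\bh}\Phi)(\bg)=\Phi(\bg\bh)-\Phi(\bg).
\end{displaymath}
It follows from the definition that
\begin{equation}\label{eAdd}
\partial_{\bh\bh'}=\partial_{\bh}+\partial_{\bh'}+\partial_{\bh}\partial_{\bh'}.
\end{equation}

\begin{Lemma}\label{lDiff}
Let $\lambda$ be a power series without monomials of degree less than $b$. Let $\bg\in D_N^r$, and let $\bh_l=(h_{l,1},\ldots,h_{l,r})\in D_{n_l}^r$, where $n_l\ge N$ for $l=1,\ldots,j$. Put $\nu=n_1+\dots+n_j$ and $E=(\partial_{\bh_j}\cdots\partial_{\bh_1}\lambda)(\bg)$.
\begin{enumerate}
\item[\emph{(a)}] We have $E\in\Delta^{\nu}$. If $b\ge j$, then $E\in\Delta^{\nu+N(b-j)}$.
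\item[\emph{(b)}] Let $b=j$, and let $\sum\alpha_{i_1\ldots i_j}Y_{i_1}\cdots Y_{i_j}$ be the component of degree $j$ of $\lambda$. Then, modulo $\Delta^{\nu+1}$,
\begin{displaymath}
E\equiv\sum_{\pi\in S_j}\ \sum_{i_1,\ldots,i_j}\alpha_{i_1\ldots i_j}(h_{\pi(1),i_1}-1)\cdots(h_{\pi(j),i_j}-1).
\end{displaymath}
\end{enumerate}
\end{Lemma}

\begin{proof}
We have
\begin{displaymath}
E=\sum_{\ve\in\{0,1\}^j}(-1)^{j-\ve_1-\dots-\ve_j}\,\lambda(\bg\bh_j^{\ve_j}\cdots\bh_1^{\ve_1}).
\end{displaymath}
Since $h^{\ve_l}=1+\ve_l(h-1)$, the element substituted here for $Y_i$ is $\sum_S\ve_Sa_{i,S}$. In this sum $S$ runs over the subsets of $\{1,\ldots,j\}$, $\ve_S=\prod_{l\in S}\ve_l$, and
\begin{displaymath}
a_{i,\emptyset}=g_i-1,\qquad a_{i,S}=g_i\prod_{l\in S}(h_{l,i}-1)\quad\mbox{for }S\ne\emptyset,
\end{displaymath}
the product being taken in decreasing order of $l$. We have $\ve_S\ve_{S'}=\ve_{S\cup S'}$. The alternating sum of $\ve_S$ over all $\ve$ is $1$ for $S=\{1,\ldots,j\}$ and $0$ otherwise. So a monomial $Y_{i_1}\cdots Y_{i_e}$ of $\lambda$, where $e\ge b$, contributes to $E$ the sum of the products
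\begin{equation}\label{eCover}
a_{i_1,S_1}\cdots a_{i_e,S_e},\qquad S_1\cup\dots\cup S_e=\{1,\ldots,j\}.
\end{equation}

Each $a_{i,S}$ lies in $\Delta^N$, and also in the power of $\Delta$ with exponent $\sum_{l\in S}n_l$. At most $j$ of the sets in (\ref{eCover}) suffice to cover $\{1,\ldots,j\}$. The corresponding factors contribute at least $\nu$ to the exponent, and each other factor contributes at least $N$. This proves (a).

A product (\ref{eCover}) lies in $\Delta^{\nu+1}$ if one of the sets is empty or two of them meet. If $e\ge j$, then in the remaining products $e=j$ and the sets are distinct singletons. Since $g_i\equiv1$ modulo $\Delta$, we obtain (b).
\end{proof}

The \textit{$b$-truncation} of a series is the sum of its terms of degree less than $b$.

\begin{Proposition}\label{pNull}
Let $1<\tau<\beta(G)^N$. Let $\SSS$ be a closed set of series in $Y_1,\ldots,Y_r$ which all have the same nonzero lowest homogeneous component, of degree $s\ge1$. Suppose that the number $M(b)$ of their $b$-truncations satisfies $\ln M(b)=O(\tau^b)$. Then the set
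\begin{displaymath}
Z=\{\bg\in D_N^r\mid\lambda(\bg)=0\mbox{ for some }\lambda\in\SSS\}
\end{displaymath}
has Haar measure zero.
\end{Proposition}

\begin{proof}
Put $\sigma=\tau^{1/N}$, so that $1<\sigma<\beta(G)$. The set $Z$ is closed, being the projection of a compact set. We normalize the measure of $D_N^r$ to $1$ and suppose that $Z$ has positive measure.

Order $\Fp$, list the monomials by nondecreasing degree, and order the series lexicographically by their coefficients. For $\bg\in Z$, let $\lambda_{\bg}$ be the least element of the compact set $\{\lambda\in\SSS\mid\lambda(\bg)=0\}$. The points $\bg$ for which the $b$-truncation of $\lambda_{\bg}$ does not exceed a given polynomial form a closed set. So this truncation is a Borel function of $\bg$.

We need a group version of the quantifier of Section \ref{sMost}. A statement about a number $n\ge N$ and a tuple $\bh\in D_n^r$ holds \textit{for most $(n,\bh)$} if, for all large $n$, it holds for all $\bh$ in an open subgroup $H_n\subset D_n^r$, where $\ln|D_n^r:H_n|=O(\sigma^n)$. If two statements hold for most $(n,\bh)$, then so does their conjunction. By induction, the same is true for any iteration of this quantifier.

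Let $P_j(\lambda,\bg,e)$ be the following assertion:
\begin{displaymath}
\begin{array}{c}
\mbox{for most }(n_j,\bh_j),\ \ldots,\ \mbox{for most }(n_1,\bh_1),\\[3pt]
(\partial_{\bh_j}\cdots\partial_{\bh_1}\lambda)(\bg)\in\Delta^{n_1+\dots+n_j+e}.
\end{array}
\end{displaymath}

\begin{Claim}
For each $j\ge0$ there is a Borel set $Z_j$ of full measure in $Z$ such that $P_j(\lambda_{\bg},\bg,e)$ holds for all $\bg\in Z_j$ and all $e\ge1$.
\end{Claim}

We can take $Z_0=Z$, since $\lambda_{\bg}(\bg)=0$. Suppose that $Z_j$ has been found, and fix $e$. For $n\ge\max(N,e)$ put $b_n=j+\lceil(n+e)/N\rceil$ and $M_n=M(b_n)$. Then $\ln M_n=O(\sigma^n)$.

Divide $Z_j$ into \textit{$n$-cells}: two points $\bg,\bg'$ are in the same cell if they lie in one coset of $D_n^r$ and the series $\lambda_{\bg},\lambda_{\bg'}$ have the same $b_n$-truncation. Each coset contains at most $M_n$ cells. Call a cell \textit{small} if it occupies less than the fraction $1/(n^2M_n)$ of its coset. The small $n$-cells have total measure at most $1/n^2$. By the Borel--Cantelli lemma, almost every $\bg\in Z_j$ lies in a small $n$-cell for only finitely many $n$. Fix such a point $\bg$, and put $\lambda=\lambda_{\bg}$.

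Let $H_n$ be the set of all $\bh\in D_n^r$ such that
\begin{equation}\label{eH}
\begin{array}{c}
\mbox{for most }(n_j,\bh_j),\ \ldots,\ \mbox{for most }(n_1,\bh_1),\\[3pt]
(\partial_{\bh}\partial_{\bh_j}\cdots\partial_{\bh_1}\lambda)(\bg)\in\Delta^{n_1+\dots+n_j+n+e}.
\end{array}
\end{equation}
By Lemma \ref{lDiff}(a), $H_n$ contains the open normal subgroup $D_{n+e}^r$. It is also closed under multiplication. This follows from (\ref{eAdd}), because by Lemma \ref{lDiff}(a) the term with $\partial_{\bh}\partial_{\bh'}$ lies in $\Delta^{n_1+\dots+n_j+2n}$, and $n\ge e$. Hence $H_n$ is an open subgroup.

Now suppose that $\bg\bh$ lies in the $n$-cell of $\bg$. Since both points are in $Z_j$, we have $P_j(\lambda,\bg,n+e)$ and $P_j(\lambda_{\bg\bh},\bg\bh,n+e)$. The series $\lambda-\lambda_{\bg\bh}$ has no monomials of degree less than $b_n$, and $N(b_n-j)\ge n+e$. So, by Lemma \ref{lDiff}(a), we also have $P_j(\lambda,\bg\bh,n+e)$. Subtracting the values at $\bg\bh$ and at $\bg$, we get (\ref{eH}). Thus $\bh\in H_n$.

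For large $n$ the cell of $\bg$ is not small, and it is contained in $\bg H_n$. So $|D_n^r:H_n|\le n^2M_n$, and $\ln|D_n^r:H_n|=O(\sigma^n)$. This proves $P_{j+1}(\lambda_{\bg},\bg,e)$. Removing from $Z_j$ one Borel null set for each $e$, we obtain $Z_{j+1}$. The Claim is proved.

\smallskip

Since $Z$ has positive measure, there is a point $\bg\in Z_s$. Let $\sum\alpha_{i_1\ldots i_s}Y_{i_1}\cdots Y_{i_s}$ be the lowest component of $\lambda_{\bg}$. Fix indices $k_1,\ldots,k_s$ with $\alpha=\alpha_{k_1\ldots k_s}\ne0$, and consider the monic polynomial
\begin{displaymath}
f(y_1,\ldots,y_s)=\alpha^{-1}\sum_{\pi\in S_s}\alpha_{k_{\pi(1)}\ldots k_{\pi(s)}}\,y_{\pi(1)}\cdots y_{\pi(s)}.
\end{displaymath}
We apply $P_s(\lambda_{\bg},\bg,1)$ to tuples $\bh_l$ having an element $h_l\in D_{n_l}$ in position $k_l$ and $1$ elsewhere. By Lemma \ref{lDiff}(b), the inclusion in this assertion then says that
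\begin{displaymath}
f(\theta_{n_1}(h_1),\ldots,\theta_{n_s}(h_s))=0\quad\mbox{in }\gr\Lambda=A(X)/I.
\end{displaymath}

It remains to pass from one quantifier to the other. Let $H$ be an open subgroup of index $p^a$ in $D_n^r$. Its intersection $H'$ with a direct factor has index at most $p^a$ in $D_n$. So $\theta_n(H')$ has codimension at most $a$ in $\theta_n(D_n)$, and the latter space contains the image of $L(X)_n$. Hence the elements $c\in L(X)_n$ such that $c+I=\theta_n(h)$ for some $h\in H'$ form a subspace of codimension at most $a$. We apply this to the quantifiers in turn, starting with $(n_s,\bh_s)$ and choosing one $h$ for each $c$. We find that
\begin{displaymath}
\mbox{for most }c_s,\ \ldots,\ \mbox{for most }c_1,\quad f(c_1,\ldots,c_s)\in I.
\end{displaymath}
Proposition \ref{pMost} now gives $\beta(G)\le\sigma$, a contradiction.
\end{proof}

We can now finish the proof of Theorem \ref{t3}.

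\begin{proof}
(i) Let $\lambda$ be the series corresponding to $w$, as in Subsection \ref{ssG}. Apply Proposition \ref{pNull} with $N=1$, $\SSS=\{\lambda\}$ and any $\tau\in(1,\beta)$.

(ii) Choose $\tau$ with $r<\tau<\beta^N$. There are at most $br^b$ monomials of degree less than $b$, so any nonempty set of series satisfies $\ln M(b)\le br^b\ln p=O(\tau^b)$. The nonzero series without constant term split, according to their lowest component, into countably many closed sets. By Proposition \ref{pNull}, almost every $\bg\in D_N^r$ satisfies $\lambda(\bg)\ne0$ for all these series. For such $\bg$ we have $w(\bg)\ne1$ for every element $w\ne1$ of the free pro-$p$ group of rank $r$. This means that $\bg$ is a basis of a free pro-$p$ subgroup.

Finally, $\dim D_n/D_{n+1}\le\dim\Delta^n/\Delta^{n+1}$. So if the left hand side does not grow subexponentially, then $\beta(G)>1$, and (ii) applies with $r=2$ and $N$ large.
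\end{proof}

\end{document}
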